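# The non-abelian Hodge correspondence for the universal Hitchin component

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every split real simple group, we prove that Hitchin's section gives a homeomorphism from the Banach space of bounded holomorphic differentials on the hyperbolic plane onto the space of positive quasisymmetric circles in the flag manifold. For $\mathrm{PGL}_d(\mathbb R)$ this solves a problem posed by Riestenberg and Smillie. It extends Hitchin's parametrization to all hyperbolic surfaces. We also answer Riestenberg and Smillie's question on non-transversality of $\Theta$-positive curves, and deduce the Schoen conjecture for every positive structure.

## 1. Introduction

Let $G$ be the group of real points of a split simple adjoint group of rank $r$, for example $\mathrm{PGL}_{r+1}(\mathbb R)$. Let $Y=G/K$ be its symmetric space, $\mathcal F$ its full flag manifold, $\Pi$ its set of simple roots, and $d_1,\dots,d_r$ the degrees of its basic invariant polynomials. Let $\mathbb H=\{z=x+iy:y>0\}$ be the hyperbolic plane. There are two candidates for a universal Hitchin component.

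The first is the Banach space $\mathcal B$ of tuples $q=(q_j\,dz^{d_j})_{j=1}^r$ of holomorphic differentials on $\mathbb H$ with
$$\|q_j\|=\sup\,(2y)^{d_j}|q_j|<\infty .$$
The Higgs bundle of $q\in\mathcal B$ in the Hitchin section has a unique harmonic metric that is compatible with the real structure and at bounded distance from the Fuchsian metric. It gives a harmonic map $f^q:\mathbb H\to Y$, defined up to $G$. For $\mathrm{PGL}_d(\mathbb R)$ this is a theorem of Li and Mochizuki [LM]. Proposition 6 below treats all $G$.

The second is the space $\mathrm{UHit}(G)$ of positive quasisymmetric curves $\xi:\mathbb{RP}^1\to\mathcal F$, modulo $G$. It carries a cross-ratio metric $\mathbf d$, and $\|\xi\|$ denotes the logarithm of the quasisymmetry constant (§2.2). For $\mathrm{PGL}_d(\mathbb R)$, Riestenberg and Smillie [RS] introduced this space. They proved that each such curve bounds a unique harmonic $\Pi$-quasi-isometric embedding, or *$\Pi$-embedding* for short. They posed the problem of showing that their harmonic maps coincide with those of Li and Mochizuki [RS, §1.4].

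**Theorem A.** *For every $q\in\mathcal B$, the map $f^q$ is a $\Pi$-embedding, and its boundary map $\xi^q$ is positive and quasisymmetric. The map*
$$\mathcal B\to\mathrm{UHit}(G),\qquad q\mapsto\xi^q,$$
*is a $\mathrm{PSL}_2(\mathbb R)$-equivariant homeomorphism. It and its inverse are bounded and uniformly continuous on bounded sets. Moreover,*
$$\|\xi^q\|\le C\big(1+\max_j\|q_j\|^{2/d_j}\big),$$
*where $C$ depends only on $G$.*

**Corollary B.** *Let $\Gamma<\mathrm{PSL}_2(\mathbb R)$ be any discrete group. Consider pairs $(\varrho,\xi)$, where $\varrho:\Gamma\to G$ is a representation and $\xi$ is a $\varrho$-equivariant positive quasisymmetric curve. The space of such pairs modulo $G$, with the metric $\mathbf d$, is homeomorphic to the Banach space of bounded holomorphic differentials of degrees $d_1,\dots,d_r$ on $\Gamma\backslash\mathbb H$. In particular it is contractible.*

The main new ingredient is an a priori estimate. It converts an upper bound on the derivative of a harmonic map into nondegeneracy at infinity.

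**Theorem C.** *Let $f:\mathbb H\to Y$ be a harmonic $\Pi$-embedding with positive boundary map $\xi$. If $f$ is $L$-Lipschitz, $L\ge1$, then $\|\xi\|\le CL^2$, where $C$ depends only on $G$.*

Its proof uses the split case of the next theorem, which also answers the Question in [RS, §7.2].

**Theorem D.** *Let a simple Lie group, not necessarily split, have a $\Theta$-positive structure in the sense of [GW]. Let $\ell$ be the length of the longest element of its restricted Weyl group.*

1. *A continuous positive curve $\mathbb{RP}^1\to\mathcal F_\Theta$ is transverse to any given flag except at no more than $2^\ell$ points.*
2. *Every $\Theta$-quasi-isometric embedding of $\mathbb H$ in the symmetric space with positive boundary map is at bounded distance from a unique harmonic map.*

**Previous results.** For closed surfaces, Corollary B is due to Hitchin [Hi], Labourie [La], Guichard [Gu] and Fock–Goncharov [FG]. We do not use their theorems, and our bounds do not depend on the surface. For $\mathrm{PGL}_2(\mathbb R)$, the bijection in Theorem A combines work of Wan [Wa] and Li–Tam [LiT] with Marković's solution of the Schoen conjecture [Ma].

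In higher rank, the results relating bounded differentials to large-scale geometry concern Higgs bundles with a cyclic symmetry. They include cubic differentials and convex domains [BH], maximal surfaces in $\mathbb H^{2,n}$ [LT], curvature bounds for cyclic and subcyclic bundles [DL], and undistortion for further cyclic families [BDL]. To my knowledge, neither inclusion between the families of [LM] and [RS] was known for any $d\ge3$.

Finiteness in Theorem D(1) is due to Saldanha–Shapiro–Shapiro [SSS] for $\mathrm{PGL}_d(\mathbb R)$. Further cases appear in [RS] and [FTWZ], and the latter conjectures a general bound for positive tuples.

**Method.** Both directions of Theorem A use the continuity method. Along a segment $tq$, Theorem C prevents the boundary curve from degenerating. Along a path of curves, we lift the Higgs field through a local diffeomorphism built from Kostant's slice.

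## 2. Preliminaries

### 2.1. Notation

The letters $c,C$ denote positive constants that depend only on $G$ and may change from line to line. Subscripts indicate further dependence.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, with Cartan involution $\iota$, and let $o\in Y$ be the point fixed by $K$. Fix a Cartan subspace $\mathfrak a\subset\mathfrak p$, simple roots $\alpha_j$, and Chevalley generators $e_j^\pm$ with $\iota e_j^+=-e_j^-$. The simple roots identify the split torus $T\supset A=\exp\mathfrak a$ with $(\mathbb R^*)^r$. Let $\ell$ be the length of the longest Weyl group element $w_0$.

Let $U,U^-$ be the opposite maximal unipotent subgroups, and let $\sigma_\infty,\sigma_0$ be the flags fixed by $TU,TU^-$. The flags transverse to $\sigma_\infty$ are the $u\sigma_0$ with $u\in U$. Let $\chi_j(u)$ be the coefficient of $e_j^+$ in $\log u$. Each $\chi_j:U\to\mathbb R$ is a homomorphism.

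Let $\rho\in\mathfrak a$ satisfy $\alpha_j(\rho)=1$ for all $j$. Rescale the fundamental weights $\omega_j$ so that $\omega_j(\rho)=1$. Then each $\omega_k$ is a convex combination of the $\alpha_j$ with strictly positive coefficients, and
$$\alpha_k=c_k\omega_k-\sum_{j\ne k}c_{kj}\omega_j,\qquad c_{kj}\ge0,\qquad \sum_{j\neq k}c_{kj}=c_k-1. \tag{1}$$

### 2.2. Positive curves

We use three facts due to Lusztig [Lu].

* **(L1)** The monoid $U_{\ge0}$ generated by the $\exp(te_j^+)$, $t\ge0$, is closed. Each of its elements is a product of at most $\ell$ generators. Hence $(\chi_1,\dots,\chi_r)$ is proper on $U_{\geq 0}$.
* **(L2)** A product of generators with positive parameters lies in the totally positive part $U_{>0}$ if its word has a reduced word for $w_0$ as a subword. Hence a product of $\ell$ elements of $U_{\ge0}$, each with all $\chi_j>0$, lies in $U_{>0}$.
* **(L3)** $U_{>0}$ is a connected component of $\{u\in U: u\sigma_0\text{ is transverse to }\sigma_0\}$.

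A triple of flags is *positive* if it equals $g(\sigma_0,u\sigma_0,\sigma_\infty)$ with $g\in G$ and $u\in U_{>0}$. Requiring $\chi_j(u)=1$ for all $j$ determines $g$ uniquely and continuously. We call this $g$ the *normalizer* of the triple. From (L3) we get:

* **(P1)** Positivity is an open and closed condition on pairwise transverse triples.

A *positive curve* is a continuous map $\xi:\mathbb{RP}^1\to\mathcal F$ sending triples of distinct points to positive triples. For $\gamma\in\mathrm{PSL}_2(\mathbb R)$, let $g_\xi(\gamma)$ be the normalizer of $\xi\gamma(0,1,\infty)$. Call $\xi$ *normalized* if $g_\xi(1)=1$. The curve $\xi\cdot\gamma=g_\xi(\gamma)^{-1}\xi\gamma$ is normalized, and
$$g_\xi(\gamma\gamma')=g_\xi(\gamma)\,g_{\xi\cdot\gamma}(\gamma'). \tag{2}$$

Write $\xi(t)=g_\xi(1)\,n(t)\sigma_0$ for $t\in\mathbb R$, with $n(t)\in U$. By (L3) and continuity, $n(s)^{-1}n(t)\in U_{>0}$ for all $s<t$. So the *coordinates* $\phi_j=\chi_j\circ n$ are continuous, strictly increasing, and fix $0$ and $1$.

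By (L1), small elements $u\in U_{\ge0}$ satisfy $\log u=\sum\chi_j(u)e_j^++O\big((\sum\chi_j(u))^2\big)$. Thus $n$ is locally Lipschitz in the parameter $\sum\phi_j$, and
$$n^{-1}dn=\sum_j e_j^+\,d\phi_j,\qquad n(0)=1. \tag{3}$$
Conversely, for continuous increasing $\phi_j$, equation (3) is solved by a finite sum of iterated Stieltjes integrals. The solution depends continuously on $\phi$ for locally uniform convergence. Its increments $n(s)^{-1}n(t)$, $s<t$, are limits of products of generators, so they lie in $U_{\ge0}$. Compare [FG] and [RS, §7.3].

A *positive quadruple* is one of the form $g(\sigma_0,u\sigma_0,uv\sigma_0,\sigma_\infty)$ with $u,v\in U_{>0}$. Its *cross ratios* are $\mathrm{cr}_j=\log(\chi_j(v)/\chi_j(u))$. Positive curves send cyclically ordered quadruples to positive quadruples. Let $\mathrm{cr}_j(\xi)$ be the cross ratios of $\xi(-1,0,1,\infty)$, and put
$$\|\xi\|=\sup_{j,\gamma}|\mathrm{cr}_j(\xi\gamma)|,\qquad \mathbf d(\xi,\xi')=\sup_{j,\gamma}|\mathrm{cr}_j(\xi\gamma)-\mathrm{cr}_j(\xi'\gamma)|,$$
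where $\gamma$ ranges over $\mathrm{PSL}_2(\mathbb R)$. The curve is *quasisymmetric* if $\|\xi\|<\infty$. For $\mathrm{PGL}_d(\mathbb R)$ this is the definition of [RS].

For the affine map $\gamma_z(t)=x+yt$, which sends $i$ to $z$, we have
$$\mathrm{cr}_j(\xi\gamma_z)=\log\frac{\phi_j(x+y)-\phi_j(x)}{\phi_j(x)-\phi_j(x-y)}. \tag{4}$$
These numbers determine $\phi_j$ on the dyadic rationals, so $\mathbf d$ is a metric on $\mathrm{UHit}(G)$. We identify $\mathrm{UHit}(G)$ with $\bigcup_R\mathcal P_R$, where $\mathcal P_R$ is the set of normalized curves with $\|\xi\|\le R$.

### 2.3. Embeddings

In this subsection $G$ need not be split. Let $\Theta\subset\Pi$ be invariant under the opposition involution, and let $\vec d$ be the $\mathfrak a^+$-valued distance on $Y$. An *$(M,\Theta)$-embedding* is an $M$-Lipschitz map $f:\mathbb H\to Y$ with
$$\alpha\big(\vec d(f(z),f(z'))\big)\ge d(z,z')/M-M\qquad(\alpha\in\Theta). \tag{5}$$
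A $\Theta$-embedding is such a map for some $M$. Coarsely Lipschitz maps can be made Lipschitz by a bounded perturbation, with uniform constants [RS, §2.2], so the Lipschitz assumption loses nothing. We use the following results.

* **(M1)** [KLP1, Theorem 1.4] A $\Theta$-embedding has a continuous boundary map $\partial f:\mathbb{RP}^1\to\mathcal F_\Theta$ sending distinct points to transverse flags. Bounded perturbations do not change $\partial f$.
* **(M2)** [RS, §6.2] If $(M,\Theta)$-embeddings converge locally uniformly, their boundary maps converge uniformly to the boundary map of the limit.
* **(M3)** For each $M$ there are $S,M'$ such that an $M$-Lipschitz map satisfying (5) whenever $d(z,z')\le S$ is an $(M',\Theta)$-embedding. This is the Morse lemma [KLP1, Theorem 1.3] followed by the local-to-global principle for Morse quasigeodesics [KLP2, §7], applied along each geodesic.
* **(RS)** [RS, §§4.3, 5.2, 6.4] Let $W_\Theta$ be generated by the reflections in $\Pi\setminus\Theta$. Suppose $\langle wH,H'\rangle\ge0$ for all $w\in W_\Theta$ and $H,H'\in\mathfrak a^+$; this always holds for $\Theta=\Pi$. Let $\mathcal Q$ be a closed family of $(M,\Theta)$-embeddings, invariant under isometries of source and target. Suppose each boundary map is transverse to any given flag outside a finite set. Then each $f\in\mathcal Q$ is at bounded distance from a unique harmonic map, and the distance is bounded uniformly over $\mathcal Q$.

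We call an embedding *positive* if its boundary map is positive. By (M1), (M2) and (P1), positivity is an open and closed condition on $(M,\Theta)$-embeddings. Indeed, it suffices to test the two triples $(0,\pm1,\infty)$.

## 3. Proof of Theorem D

In this section $G$ has a $\Theta$-positive structure. Let $\sigma_0,\sigma_\infty\in\mathcal F_\Theta$ be the standard flags, and let $U_\Theta$ be the unipotent radical of the stabilizer of $\sigma_\infty$. For $\alpha\in\Theta$, let $\mathfrak u_\alpha$ be the sum of the root spaces $\mathfrak g_\beta$ with $\beta\equiv\alpha$ modulo the span of $\Pi\setminus\Theta$. From [GW, GLW] we need property (P1) and the following.

* **(P2)** If $u,v\in U_\Theta$ and $(u\sigma_0,v\sigma_0,\sigma_\infty)$ is positive, then the $\mathfrak u_\alpha$-component of $\log(u^{-1}v)$ is interior to a closed convex $A$-invariant cone in $\mathfrak u_\alpha$ that contains no line.

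Let $\chi_\alpha(u)$ be the $\mathfrak g_\alpha$-component of $\log u$. This is a homomorphism. In the situation of (P2),
$$\chi_\alpha(u)\ne\chi_\alpha(v). \tag{6}$$
Indeed, the projection $\mathfrak u_\alpha\to\mathfrak g_\alpha$ is a limit of elements of $A$, so it preserves the cone. If it killed an interior point, the cone would contain $\mathfrak g_\alpha$.

Let $\xi$ be a positive curve. For a flag $\tau$, let $Z(\tau)$ be the closed set of $t$ for which $\xi(t)$ is not transverse to $\tau$.

**Claim.** *If $s\neq t$ lie in one component $J$ of the complement of $Z(\tau)$, then $(\xi(s),\xi(t),\tau)$ is positive.*

Fix $t_0\in J$ and $t_1\ne t_0$. The flags transverse to $\xi(t_0)$ form a cell, so we can join $\xi(t_1)$ to $\tau$ by a path in it. For distinct $s,t$ near $t_0$, the whole path is transverse to $\xi(s)$ and $\xi(t)$. By (P1), the claim holds for these $s,t$. Any other pair of distinct points in $J$ can be moved to such a pair, so (P1) gives the claim.

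Now let $\mathbf c,\mathbf c'$ be adjacent chambers of the spherical building, with $\Theta$-parts $\tau,\tau'$. Suppose $Z(\tau)$ is finite. We show that
$$\#Z(\tau')\le2\max(\#Z(\tau),1). \tag{7}$$
Let $\alpha$ be the type of the adjacency. If $\alpha\notin\Theta$, then $\tau'=\tau$. Otherwise, apply an element of $G$ so that $\mathbf c$ is the standard chamber, $\tau=\sigma_\infty$, and $\mathbf c'=s_\alpha\mathbf c$.

Among the chambers of the $\alpha$-panel of $\mathbf c$, only $\mathbf c'$ fails to be opposite to $w_0\mathbf c$. If $u\in U_\Theta$ and $\chi_\alpha(u)\ne0$, then $u^{-1}\mathbf c'$ is another chamber of this panel. So $u\sigma_0$ is transverse to $\tau'$.

Hence every flag $u\sigma_0$ that is not transverse to $\tau'$ has $\chi_\alpha(u)=0$. By the Claim and (6), each component of the complement of $Z(\tau)$ contains at most one point of $Z(\tau')$. This proves (7).

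Since $Z(\xi(\infty))=\{\infty\}$ and any two chambers are joined by a gallery of length at most $\ell$, part (1) follows.

For part (2), apply (RS) to the family of positive $(M,\Theta)$-embeddings. It remains to check the angle condition. By the classification in [GW], either $\Theta=\Pi$, or the root system has type $B_n$, $C_n$ or $F_4$ and $\Theta$ is the set of long simple roots. In the second case $W_\Theta$ permutes the positive long roots. So $W_\Theta\mathfrak a^+$ lies in one closed chamber of the system of long roots. That system has full rank, so vectors in this chamber have nonnegative inner products. ∎

From now on $G$ is split and $\Theta=\Pi$.

## 4. Length measures

For $g\in G$ and $p\in Y$, define $H_g(p)\in\mathfrak a$ by $g^{-1}p\in U^-\exp(H_g(p))\,o$. The Busemann cocycle
$$\beta_\sigma(p,p')=H_g(p')-H_g(p)$$
depends only on $\sigma=g\sigma_0$. Each function $\omega_j\beta_\sigma(p,\cdot)$ is a positive multiple of a Busemann function, so it is convex and $C$-Lipschitz. Let $\nu_j(\sigma,p')$ be its gradient at $p'$.

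For a positive curve $\xi(t)=g\,n(t)\sigma_0$, with $g=g_\xi(1)$, define atomless measures on $\mathbb{RP}^1$ by
$$dm_p^j(t)=e^{-\alpha_j(H_{gn(t)}(p))}\,d\phi_j(t).$$
They satisfy
$$dm^j_{p'}(t)=e^{-\alpha_j(\beta_{\xi(t)}(p,p'))}\,dm_p^j(t). \tag{8}$$

**Lemma 1.**

1. *On $\mathbb R$, the curve $\xi$ has a lift $\hat\xi(t)\in K$ with $\xi=\hat\xi\sigma_0$ and $\hat\xi^{-1}d\hat\xi=\sum_j(e_j^+-e_j^-)\,dm_o^j$.*
2. *Up to a fixed positive factor, $m_p^j$ is the arclength of $t\mapsto\nu_j(\xi(t),p)$. In particular it is natural under Möbius reparametrization, and for $s,s'$ in an arc $J$,*
$$|\nu_j(\xi(s),p)-\nu_j(\xi(s'),p)|\le C\,m_p^j(J). \tag{9}$$
3. *The total mass of $m_p^j$ is at most a constant $\Lambda$ depending only on $G$.*

*Proof.* The construction is $G$-equivariant, so take $p=o$.

(1) Use the Iwasawa decomposition $gn(t)=\hat\xi(t)e^{-H(t)}u^-(t)$, where $H(t)=H_{gn(t)}(o)$. By (3),
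$$\hat\xi^{-1}d\hat\xi\equiv\sum_j e^{-\alpha_j(H)}e_j^+\,d\phi_j \pmod{\mathfrak a\oplus\mathfrak u^-}.$$
The left side is $\mathfrak k$-valued, which gives the formula.

(2) We have $\nu_j(\xi(t),o)=\mathrm{Ad}(\hat\xi(t))\omega_j^\sharp$, where $\omega_j^\sharp\in\mathfrak a$ is dual to $\omega_j$. The bracket $[e_k^+-e_k^-,\omega_j^\sharp]$ is nonzero exactly when $k=j$. Now differentiate using part (1).

(3) Let $\Sigma=U^-s_j\sigma_\infty$, where $s_j$ is the simple reflection. This is a Schubert cell of codimension one, consisting of flags not transverse to $\sigma_0$. Its normal space at $s_j\sigma_\infty$ is the root space of $\alpha_j$.

Conjugating $X=\sum_k a_k(e_k^+-e_k^-)$ by $U^-$ does not change its $e_j^+$-coefficient. Hence at $\tau\in\Sigma$, the normal component of the vector field $X$ has length $|a_j|\,\mathcal J(\tau)$. Here we use a fixed $K$-invariant metric on $\mathcal F$, and $\mathcal J>0$ is independent of $X$.

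By Theorem D(1), the map $\mathbb R\times\Sigma\to\mathcal F$, $(t,\tau)\mapsto\hat\xi(t)\tau$, is at most $2^\ell$-to-one. It is locally Lipschitz in the parameter $\sum\phi_k$. The area formula gives
$$m_o^j(\mathbb R)\int_\Sigma\mathcal J\le2^\ell\,\mathrm{vol}(\mathcal F).\qquad∎$$

## 5. Quasisymmetric curves and their harmonic extensions

This section adapts [RS, §7] to all split groups and adds a connectedness statement.

Let $\mathrm{QS}_R$ be the set of increasing homeomorphisms of $\mathbb R$ that fix $0$ and $1$ and for which (4) is bounded by $R$ in absolute value. This set is compact for locally uniform convergence, and its members satisfy $|\phi(t)|\ge c_R|t|^{c_R}$ for $|t|\ge1$ [Ah].

**Lemma 2.**

1. *Each $\phi\in\mathrm{QS}_R^r$ is the coordinate tuple of a unique normalized positive curve $\xi[\phi]$. This curve depends continuously on $\phi$ for uniform convergence on $\mathbb{RP}^1$, and $\|\xi[\phi]\|\le C_R$.*
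2. *$\mathcal P_R$ is compact for uniform convergence.*
3. *Every $\xi\in\mathrm{UHit}(G)$ is joined to the Fuchsian curve $\xi[\mathrm{id},\dots,\mathrm{id}]$ by a $\mathbf d$-continuous path in some $\mathcal P_{R'}$.*

*Proof.* (1) Solve (3), and set $\xi[\phi](t)=n(t)\sigma_0$ and $\xi[\phi](\infty)=\sigma_\infty$. Cutting $[s,t]$ into $\ell$ pieces and using (L2) gives $n(s)^{-1}n(t)\in U_{>0}$. So distinct points have transverse images.

For $t\ne0$, let $a_t\in T$ have simple root values $\phi_j(t)$, and put $\phi^{(t)}_j(s)=\phi_j(ts)/\phi_j(t)$. Then $\phi^{(t)}\in\mathrm{QS}_R^r$, and (3) gives
$$\xi[\phi](t)=a_t\,\xi[\phi^{(t)}](1). \tag{10}$$
The flags $\xi[\phi^{(t)}](1)$ lie in a fixed compact subset of $U^-\sigma_\infty$. So $\xi[\phi](t)\to\sigma_\infty$ as $|t|\to\infty$, uniformly in $\phi$. This proves continuity of the curve and continuous dependence on $\phi$. The triples $(0,\pm1,\infty)$ have positive images by (10), so the curve is positive by (P1).

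Every $\gamma\in\mathrm{PSL}_2(\mathbb R)$ has the form $\gamma_z\gamma'$ with $\gamma'\in\mathrm{PSO}(2)$. The coordinates of $\xi[\phi]\cdot\gamma_z$ again lie in $\mathrm{QS}_R^r$. The function
$$(\phi,\gamma')\mapsto\mathrm{cr}_j(\xi[\phi]\gamma') \tag{11}$$
is continuous on the compact space $\mathrm{QS}_R^r\times\mathrm{PSO}(2)$. This bounds $\|\xi[\phi]\|$.

(2) By (4), $\mathcal P_R$ is a closed subset of the compact family in part (1).

(3) By the Beurling–Ahlfors theorem, each $\phi_j$ extends to a quasiconformal map of $\mathbb H$, with Beltrami coefficient $\mu_j$. For $t\in[0,1]$, let $\phi_{t,j}$ be the boundary value of the quasiconformal self-map of $\mathbb H$ with coefficient $t\mu_j$ that fixes $0,1,\infty$. These all lie in a single set $\mathrm{QS}_{R''}$.

Suppose $t_n-t'_n\to0$, and let $z_n\in\mathbb H$ be arbitrary. The coordinates of $\xi[\phi_{t_n}]\cdot\gamma_{z_n}$ and $\xi[\phi_{t'_n}]\cdot\gamma_{z_n}$ differ by postcomposition with boundary values of normalized quasiconformal maps whose dilatations tend to $1$. Those maps converge to the identity. Uniform continuity of (11) then gives $\mathbf d(\xi[\phi_{t_n}],\xi[\phi_{t'_n}])\to0$. ∎

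**Lemma 3.** *If $f$ is a positive $(M,\Pi)$-embedding with boundary map $\xi$, then $\|\xi\|\le C_M$, and $d(f(\gamma i),g_\xi(\gamma)o)\le C_M$ for all $\gamma$.*

*Proof.* The positive $(M,\Pi)$-embeddings with $f(i)=o$ form a compact set. By (M2), $\mathrm{cr}_j(\partial f)$ and $g_{\partial f}(1)$ are continuous on this set, hence bounded. Apply this to suitable $G$-translates of the maps $f\gamma$. ∎

**Proposition 4.** *Each $\xi\in\mathcal P_R$ is the boundary map of a unique harmonic $\Pi$-embedding $f_\xi$. It is a $(C_R,\Pi)$-embedding. The map $\xi\mapsto f_\xi$ is continuous from $\mathcal P_R$, with uniform convergence, to $C^\infty_{\mathrm{loc}}$.*

*Proof.* Put $\bar f(z)=g_\xi(\gamma_z)o$. The cocycle (2) is continuous on $\mathcal P_R\times\mathrm{PSL}_2(\mathbb R)$, and $\mathcal P_R$ is compact. Hence $\bar f$ is $C_R$-coarsely Lipschitz, and $d(\bar f(\gamma i),g_\xi(\gamma)o)\le C_R$ for all $\gamma$.

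Any two points of $\mathbb H$ have the form $\gamma(i),\gamma(ti)$ with $t\ge1$, and their distance is $\log t$. Their images lie within $C_R$ of $g_\xi(\gamma)o$ and $g_\xi(\gamma)a_to$, where $a_t\in A$ is defined as in (10) from the coordinates of $\xi\cdot\gamma$. The growth bound for $\mathrm{QS}_R$ gives (5). Letting $t\to\infty$ shows that the boundary value at $\gamma\infty$ is $g_\xi(\gamma)\sigma_\infty=\xi(\gamma\infty)$.

Make $\bar f$ Lipschitz and apply (RS) and Theorem D(1). This gives a harmonic map $f_\xi$ within $C_R$ of $\bar f$. It is $C_R$-Lipschitz by the interior gradient estimate [RS, §2.3]. Uniqueness follows from Lemma 3 and (RS).

If $\xi_n\to\xi$ in $\mathcal P_R$, the maps $f_{\xi_n}$ subconverge smoothly by elliptic regularity. By (M2) and uniqueness, every limit is $f_\xi$. ∎

## 6. Proof of Theorem C

Let $f,\xi,L$ be as in Theorem C. For $z=x+iy$, put $I_z=[x-y,x+y]$. We first show that, seen from $f(z)$, the arc $\xi(I_z)$ is not short in any root direction.

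**Proposition 5.** *For all $z$ and $j$, we have $m^j_{f(z)}(I_z)\ge e^{-CL^2}$.*

*Proof.* Define $V(z)\in\mathfrak a$ by
$$\alpha_j(V(z))=-\log\big(m^j_{f(z)}(I_z)/\Lambda\big)\ge0,$$
and let $D=\sup_{z,k}\omega_k(V(z))$. It suffices to prove $D\le CL^2$.

First, $D$ is finite. By Lemma 3 and (8), $m^j_{f(z)}(I_z)$ is comparable, uniformly in $z$, to the mass $m_o^j([-1,1])$ of the normalized curve $\xi\cdot\gamma_z$. For normalized curves this mass is bounded below, because $\phi_j(1)-\phi_j(0)=1$ and $n([0,1])$ lies in a fixed compact set by (L1).

Choose $z_0$ and $k$ with $\omega_k(V(z_0))\ge D-1$. After an affine change of variable, $z_0=i$. By (1),
$$\alpha_k(V(i))\ge c_k(D-1)-(c_k-1)D=D-c_k. \tag{12}$$

Let $N\ge1$ be an integer, to be chosen later, and put $\varepsilon=2^{-N}$. Fix a smooth probability density $\psi$ supported in $[0,\frac12]$. For $t\in[0,\frac12]$ and $s\in\mathbb R$, set
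$$z_t=t+i\varepsilon,\qquad J_t=I_{z_t}\subset[-1,1],\qquad b_s(z)=\beta_{\xi(s)}(f(i),f(z)).$$
We will show that if $D$ is too large, the $\psi$-average of $\omega_k(V(z_t))$ exceeds $D$.

*Step 1: the average distortion is bounded independently of $N$.* This is an averaged form of Denjoy's distortion argument. Let $\pi_t$ be the broken geodesic that passes through the points
$$w_n(t)=2^{-n}(\lfloor2^nt\rfloor+i),\qquad n=0,\dots,N,$$
and then ends at $z_t$. It starts at $i$ and has $N+1$ edges, each of length at most $2$. Integrate (9) along $f\circ\pi_t$. For $s,s'$ in an interval $J$, we get
$$\big|\omega_j\big(b_s(z_t)-b_{s'}(z_t)\big)\big|\le CL\int_{\pi_t}m^j_{f(w)}(J)\,|dw|, \tag{13}$$
where $|dw|$ is hyperbolic arclength.

Let $E(t)=\sup_{s\in J_t}|b_s(z_t)-b_t(z_t)|$. For fixed $w$, Fubini's theorem and Lemma 1(3) give
$$\int m^j_{f(w)}(J_t)\,dt\le2\varepsilon\Lambda .$$
As $t$ varies, there are at most $2^n$ different edges $[w_{n-1}(t),w_n(t)]$. The last edge contributes at most $2\Lambda$ to the integral in (13). Therefore
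$$\int_0^{1/2}E(t)\,dt\le CL\Big(1+\sum_{n=1}^N2^n\varepsilon\Big)\le CL. \tag{14}$$

*Step 2: subdivision gains $N\log2$.* By (8),
$$\alpha_j(V(z_t))\ge-\log\big(m^j_{f(i)}(J_t)/\Lambda\big)+\alpha_j(b_t(z_t))-CE(t).$$
Also $\int\psi(t)\,m^j_{f(i)}(J_t)\,dt\le C\varepsilon\, m^j_{f(i)}([-1,1])$. Jensen's inequality and (14) give
$$\int\psi\,\alpha_j(V(z_t))\,dt\ge\alpha_j(V(i))+N\log2+\int\psi\,\alpha_j(b_t(z_t))\,dt-CL .$$
Since $\omega_k$ is a convex combination of the $\alpha_j$, the same inequality holds for $\omega_k$. Its left side is then at most $D$, while $\omega_k(V(i))\ge D-1$. Hence
$$N\log2+\int\psi\,\omega_k(b_t(z_t))\,dt\le CL. \tag{15}$$

*Step 3: the flag can be frozen.* By (12) and (8), we have $m^k_{f(w)}([-1,1])\le e^{CLN-D}$ for $w\in\pi_t$. So (13) gives
$$\big|\omega_k(b_t(z_t))-\omega_k(b_0(z_t))\big|\le e^{CLN-D}. \tag{16}$$

*Step 4: harmonicity.* The function $u=\omega_k\circ b_0$ is a convex function composed with a harmonic map, so it is subharmonic. It is $CL$-Lipschitz, and $u(i)=0$.

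Let $\bar u(y)=\int\psi(t)\,u(t+iy)\,dt$. Then $|\bar u(1)|+|\bar u'(1)|\le CL$. For $0<y\le1$,
$$\bar u''(y)\ge-\int\psi''(t)\,u(t+iy)\,dt\ge-CL(1+|\log y|).$$
The right side is integrable on $(0,1]$. Integrating twice gives
$$\int\psi\,\omega_k(b_0(z_t))\,dt=\bar u(\varepsilon)\ge-CL. \tag{17}$$

Combining (15), (16) and (17), we obtain a constant $C_1=C_1(G)$ such that
$$N\log2\le C_1L+e^{C_1LN-D}\qquad\text{for every }N\ge1.$$
Take $N=\lceil(C_1L+1)/\log2\rceil$. Then $D\le C_1LN\le CL^2$. ∎

**From lengths to cross ratios.** It suffices to prove $|\mathrm{cr}_j(\xi)|\le CL^2$ when $f(i)=o$, since this can then be applied to translates of each $f\gamma$. Write $m^j=m_o^j$.

Embed $\mathcal F$ in $\mathfrak p$ as a regular $K$-orbit. Call a pair of flags *$\eta$-transverse* if its Euclidean distance from the set of non-transverse pairs is at least $\eta$. There are constants $\eta_0,p>0$, depending only on $G$, such that the following hold for $0<\eta\le\frac12$.

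* **(a)** Suppose $\sum_jm^j([s,t])\le\eta_0$, and $[s,t]$ can be cut into $\ell$ intervals, each with all masses $m^j\ge\eta$. Then $\xi(s)$ and $\xi(t)$ are $\eta^p$-transverse.
* **(b)** If $(\tau_1,\tau_2,\tau_3,\tau_4)$ is a positive quadruple and $\tau_1,\tau_3,\tau_4$ are pairwise $\eta$-transverse, then $\tau_2$ and $\tau_4$ are $\eta^p$-transverse.
* **(c)** A pairwise $\eta$-transverse positive quadruple has $e^{-|\mathrm{cr}_j|}\ge\eta^p$.

In each case we give a positive lower bound over a semialgebraic family depending on $\eta$. The best such bound is a positive monotone semialgebraic function of $\eta$, so it is at least a power of $\eta$.

For (a), take $\eta_0$ small. By Lemma 1(1), $\hat\xi(s)^{-1}\hat\xi(t')$ stays near $1$ for $t'\in[s,t]$. It therefore factors as $u(t')b(t')$, with $u\in U$ and $b\in AU^-$ near $1$. Computing modulo $\mathfrak a\oplus\mathfrak u^-$ gives
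$$u^{-1}du=\sum_j\lambda_j\,e_j^+\,dm^j,\qquad \tfrac12\le\lambda_j\le2.$$
So $u(t)$ is a product of $\ell$ elements of $U_{\ge0}$ with all $\chi_j\in[\eta/2,2\eta_0]$. By (L1) and (L2), such products form a compact semialgebraic subset of $U_{>0}$. The pair $(\xi(s),\xi(t))$ is a $K$-translate of $(\sigma_0,u(t)\sigma_0)$.

For (b), the pairwise $\eta$-transverse positive triples form a compact set, by (P1). So the normalizer $g$ of $(\tau_1,\tau_3,\tau_4)$ is bounded. The quadruple is $g(\sigma_0,u\sigma_0,uv\sigma_0,\sigma_\infty)$ with $\chi_j(u)\le\chi_j(uv)=1$, so $u$ is bounded too. Thus $(\tau_2,\tau_4)$ lies in a compact set of transverse pairs.

For (c), the triples $(\tau_1,\tau_2,\tau_4)$ and $(\tau_2,\tau_3,\tau_4)$ lie in that same compact set of positive triples. This bounds the cross ratios.

Now measure arcs of $\mathbb{RP}^1$ by their visual angle from $i$. An arc of angle $\vartheta$ can be rotated to $I_{iy}$, with $y$ depending only on $\vartheta$. By Proposition 5 and (8), it has $m^j\ge e^{-C_\vartheta L^2}$ for all $j$.

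Call two points *separated* if their flags are $e^{-CL^2}$-transverse. The constant $C$ will be increased a bounded number of times.

The points $-1,0,1,\infty$ cut the circle into four open arcs. By Lemma 1(3), each contains a closed subarc $J$ of a fixed angle $\vartheta(G)$ with $\sum_jm^j(J)\le\eta_0$. Cut $J$ into $2\ell$ equal parts. By (a), its endpoints and midpoint are pairwise separated. By (b), its midpoint is separated from every point outside $J$.

So each of $-1,0,1,\infty$ forms a pairwise separated triple with the two neighbouring midpoints. By (b) again, $-1,0,1,\infty$ are pairwise separated. Finally, (c) gives $|\mathrm{cr}_j(\xi)|\le CL^2$. ∎

## 7. Harmonic maps in the Hitchin section

### 7.1. The slice

Let $G_{\mathbb C}$ be the complex adjoint group. Put $K_{\mathbb C}=G_{\mathbb C}^\iota=K\exp(i\mathfrak k)$ and $X^*=-\iota\bar X$. Take the principal triple
$$\Big(\sum r_je_j^+,\ 2\rho,\ \sum r_je_j^-\Big),\qquad r_j>0.$$
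The Cayley transform, which is unitary, carries it to a triple $(\mathsf e,\mathsf h,\mathsf f)$ with $\mathsf h\in i\mathfrak k$ and $\mathsf e=\mathsf f^*\in\mathfrak p_{\mathbb C}$.

For $X\in\mathfrak p_{\mathbb C}$, the dimension of its centralizer in $\mathfrak p_{\mathbb C}$ exceeds that of its centralizer in $\mathfrak k_{\mathbb C}$ by $\dim\mathfrak p-\dim\mathfrak k=r$ [KR]. So the centralizer of a regular $X$ lies in $\mathfrak p_{\mathbb C}$. Choose a basis $\mathsf e_j$ of the centralizer of $\mathsf e$ with $[\mathsf h,\mathsf e_j]=2(d_j-1)\mathsf e_j$, and put
$$\mathcal S=\mathsf f+\bigoplus_j\mathbb C\,\mathsf e_j\subset\mathfrak p_{\mathbb C}.$$

We use the following results of Kostant [Ko1, Ko2]. The elements of $\mathcal S$ are regular. The coordinates on $\mathcal S$ are the restrictions of homogeneous generators $P_j$ of the invariant polynomials. Finally, let $\mathfrak b'$ be the Borel subalgebra containing $\mathsf e$, and $U'$ its unipotent group. Then
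$$U'\times\mathcal S\to\mathsf f+\mathfrak b',\qquad(u,s)\mapsto\mathrm{Ad}(u)s, \tag{18}$$
is an isomorphism.

It follows that
$$\Psi:K_{\mathbb C}\times\mathcal S\to\mathfrak p_{\mathbb C},\qquad\Psi(\kappa,s)=\mathrm{Ad}(\kappa)s,$$
is a local biholomorphism. Indeed, the dimensions agree. If $[X,s]+v=0$ with $X\in\mathfrak k_{\mathbb C}$ and $v$ tangent to $\mathcal S$, then applying the $dP_j$ gives $v=0$, and regularity gives $X=0$.

### 7.2. Hitchin maps

A *frame* of $f:\mathbb H\to Y$ is a map $F:\mathbb H\to G$ with $f=Fo$. For a smooth frame, write
$$F^{-1}dF=\mathcal A+\frac{\Phi\,dz+\Phi^*d\bar z}{2y},$$
where $\mathcal A$ is $\mathfrak k$-valued and $\Phi:\mathbb H\to\mathfrak p_{\mathbb C}$. The norm $|\Phi|$ is a constant multiple of $|df|$. Changing the frame conjugates the Higgs field $\Phi$ pointwise by $K$, so $\Phi$ is also defined for continuous frames. The map $f$ is harmonic exactly when $(\partial_{\bar z}+\mathrm{ad}\,\mathcal A_{\bar z})(\Phi/2y)=0$.

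Call a harmonic map a *Hitchin map* if $\Phi$ has a *bounded lift*. This means that $\Phi=\Psi(\kappa,s)$ for a continuous map $(\kappa,s)$ with relatively compact image.

We check that this agrees with the usual notion. In a smooth frame, any continuous lift is smooth. Define $q$, $\theta_q$ and $g$ by
$$s=\mathsf f+\sum(2y)^{d_j}q_j\mathsf e_j,\qquad\theta_q=\mathsf f+\sum q_j\mathsf e_j,\qquad g=\kappa\,(2y)^{\mathsf h/2}.$$
Then $\Phi/2y=\mathrm{Ad}(g)\theta_q$, and
$$(2y)^{d_j}q_j=P_j(\Phi). \tag{19}$$
Harmonicity reads
$$\partial_{\bar z}\theta_q+[g^{-1}\partial_{\bar z}g+g^{-1}\mathcal A_{\bar z}g,\ \theta_q]=0.$$
Since $d\Psi$ is injective, $q$ is holomorphic and $\mathcal A_{\bar z}=-(\partial_{\bar z}g)g^{-1}$. So $g$ identifies the Higgs bundle of $f$ with $(\bar\partial,\theta_q\,dz)$, the Higgs bundle of $q$ in the Hitchin section. Flatness of $F^{-1}dF$ says that $h=g^*g\in\exp(i\mathfrak k)$ solves Hitchin's equation
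$$\partial_{\bar z}(h^{-1}\partial_zh)=[\theta_q,\ h^{-1}\theta_q^*h]. \tag{20}$$

Conversely, a solution with values in $\exp(i\mathfrak k)$ gives a harmonic map, unique up to $G$, together with a lift. The lift is bounded exactly when $q\in\mathcal B$ and $h$ is at bounded distance from the Fuchsian metric $h_0=(2y)^{\mathsf h}$.

If $f$ is a Hitchin map with differentials $q$, then $f\gamma$ is a Hitchin map with differentials $\gamma^*q$. Indeed, its Higgs field is $\lambda\,\Phi\circ\gamma$ with $\lambda=\gamma'/|\gamma'|$, and $\mathrm{Ad}(\lambda^{\mathsf h/2})$ carries $\lambda\mathcal S$ to $\mathcal S$.

Let $\mathcal B_R$ be the closed ball of radius $R$ in $\mathcal B$. It is compact for locally uniform convergence.

**Proposition 6.** *For each $q\in\mathcal B_R$ there is a Hitchin map $f^q$ with differentials $q$, unique up to $G$. Moreover:*

1. *$f^q$ is $C(1+\max_j\|q_j\|^{1/d_j})$-Lipschitz.*
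2. *Every bounded lift takes values in a compact set $\mathcal K_R\subset K_{\mathbb C}\times\mathcal S$ depending only on $R$.*
3. *If $q_n\to q$ locally uniformly in $\mathcal B_R$ and $f^{q_n}(i)=o$, then a subsequence of $f^{q_n}$ converges smoothly to a representative of $f^q$.*

*Proof.* We follow the strategy of [Li] and [LM]. Take a representation of $G_{\mathbb C}$ with a Hermitian product invariant under the compact form. For a nonvanishing holomorphic function $v$ with values in it, (20) gives the standard inequality
$$\Delta\log|gv|^2\ge\frac{|\Phi^*gv|^2-|\Phi gv|^2}{|gv|^2},\qquad\Delta=4y^2\partial_z\partial_{\bar z}. \tag{21}$$

*Proof of (1).* This is Simpson's main estimate. Put $Q=1+\max_j\|q_j\|^{1/d_j}$. A normal nilpotent element is zero, so by homogeneity
$$|X|^4\le C\Big(|[X,X^*]|^2+\sum_j|P_j(X)|^{4/d_j}\Big).$$
Apply (21) to $v=\theta_q$, and use (19) and $\Delta\log y=-1$. This gives $\Delta\log|\Phi|^2\ge c|\Phi|^2$ wherever $|\Phi|\ge CQ$. The Ahlfors–Schwarz lemma on a ball of radius one gives $|\Phi|\le CQ$ at its centre.

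*Proof of (2).* Transport $\mathfrak a,\alpha_j,\omega_j$ by the Cayley transform, and let $\mathsf f=\sum\mathsf f_j$ be the root decomposition of $\mathsf f$. Use the Iwasawa decomposition of $G_{\mathbb C}$ to write $\kappa=\upsilon e^{-H}u$, with $\upsilon$ unitary and $u\in U'$. Then
$$X:=\mathrm{Ad}(\upsilon^{-1})\Phi=\mathrm{Ad}(e^{-H}u)s\ \in\ \sum_je^{\alpha_j(H)}\mathsf f_j+\mathfrak b'. \tag{22}$$

Let $v$ be a unit highest weight vector whose weight $\lambda$ is a positive multiple of $\omega_k$. Then
$$\log|gv|^2=\lambda(\mathsf h)\big(\log2y-\omega_k(H)\big),$$
$$|Xv|^2=|\langle Xv,v\rangle|^2+\lambda(\mathsf h)e^{2\alpha_k(H)},\qquad|X^*v|\ge|\langle Xv,v\rangle|.$$
So (21) yields
$$\Delta\,\omega_k(H)\le e^{2\alpha_k(H)}-1. \tag{23}$$

Suppose $\min_k\inf\omega_k(H)=-\mu<0$, and let $k$ attain the minimum. Since $H$ is bounded, the Omori–Yau principle gives points along which $\omega_k(H)\to-\mu$ and $\liminf\Delta\omega_k(H)\ge0$. By (1) of §2.1, $\limsup\alpha_k(H)\le-\mu$ along these points. This contradicts (23). So $\omega_k(H)\ge0$ for all $k$.

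By (22) and part (1), $\alpha_j(H)\le C_R$ for all $j$. These two sets of inequalities confine $H$ to a compact set. Then $\mathrm{Ad}(u)s$ is bounded, and (18) bounds $u$. This proves (2).

*Compactness.* Consider harmonic maps $f_n$ with $f_n(i)=o$, defined on domains exhausting $\mathbb H$. Suppose that on each compact set their lifts eventually take values in $\mathcal K_R$, which we take to be $K$-invariant. These maps are uniformly Lipschitz on compact sets, so they subconverge smoothly. So do their Higgs fields, in the frames with values in $\exp\mathfrak p$. Since $\Psi$ is a local diffeomorphism, the lifts have locally bounded derivatives and also subconverge. The limit is a Hitchin map. Together with uniqueness, this proves (3).

*Existence.* On a hyperbolic disc $\Omega\Subset\mathbb H$, solve (20) for a Hermitian metric $h$ on the adjoint bundle, with $h=h_0$ on $\partial\Omega$. Donaldson's theorem gives a unique solution, and $\det h=1$; see [Do] and [LM, §2.1].

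We show that $h\in\exp(i\mathfrak k)$ by a Kempf–Ness argument. Regard the Lie bracket as a tensor $v$. It is killed by $\theta_q$. So (21), applied to $\mathrm{GL}(\mathfrak g_{\mathbb C})$, shows that $\log|h^{1/2}v|$ is subharmonic. Hence $|h^{1/2}v|\le|v|$ on $\Omega$.

By Schur's lemma for the compact form, the linear form $X\mapsto\langle Xv,v\rangle$ on $\mathrm{End}(\mathfrak g_{\mathbb C})$ is a multiple of the trace. So $t\mapsto|h^tv|^2$ has zero derivative at $0$. This function is strictly convex unless $(\log h)v=0$. Therefore $\log h$ is a derivation, and $\log h\in\mathfrak p\oplus i\mathfrak k$. Since $\iota\theta_q=-\theta_q$, the metric $\iota h\iota$ solves the same Dirichlet problem. Thus $\log h\in i\mathfrak k$.

On $\partial\Omega$ we have $H=0$. So (23) and the ordinary maximum principle give $\omega_k(H)\ge0$ on $\Omega$. The estimates in (1) and (2) then hold at distance at least one from $\partial\Omega$. Let $\Omega$ exhaust $\mathbb H$ and use compactness.

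*Uniqueness.* Write a second solution as $g^*e^Xg$, with $X:\mathbb H\to i\mathfrak k$ bounded. Simpson's identity ([Si, Lemma 3.1], [LM, §2.3]) in the adjoint representation gives
$$\Delta\,\mathrm{tr}\,e^X\ge\big|[\Phi,e^X]e^{-X/2}\big|^2\ge\delta\,|[\Phi,X]|^2\ge\delta'|X|^2$$
for some $\delta,\delta'>0$. The middle inequality holds entrywise in an eigenbasis of $X$. The last holds because $\Phi$ stays in a compact set of regular elements of $\mathfrak p_{\mathbb C}$.

By the Omori–Yau principle, $\sup\mathrm{tr}\,e^X=\dim\mathfrak g$. Since $X$ is Hermitian and traceless, $X=0$. ∎

## 8. Proof of Theorem A and Corollary B

Each of $\mathcal B_R$ and $\mathcal P_R$ has a compact topology, which we call *weak*. Each also has a $\mathrm{PSL}_2(\mathbb R)$-invariant metric, given by the norm or by $\mathbf d$. This metric is weakly lower semicontinuous. Hence:

**(U)** *Let $\Xi$ be a weakly continuous map from one of these spaces to a metric space. For each $\varepsilon>0$ there is $\delta>0$ such that, whenever $a$ and $a'$ are at distance at most $\delta$,*
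$$d\big(\Xi(a\cdot\gamma),\Xi(a'\cdot\gamma)\big)<\varepsilon\quad\text{for all }\gamma\in\mathrm{PSL}_2(\mathbb R).$$

Otherwise, translating and taking weak limits would give two points at distance zero with different images.

The map $f^0$ is the totally geodesic plane of the principal $\mathrm{PGL}_2(\mathbb R)$. It is a $\Pi$-embedding whose boundary map is the Fuchsian curve. Both continuity arguments start there.

**Step 1: every $f^q$ is a positive embedding.** Fix $q\in\mathcal B_R$. By Proposition 6(1), the maps $f^{tq}$, $0\le t\le1$, have a common Lipschitz constant $L$. By Theorem C and Proposition 4, there is $M\ge L$, independent of $t$, with this property: if $f^{tq}$ is a positive $\Pi$-embedding, then it is an $(M,\Pi)$-embedding.

Let $S,M'$ be given by (M3) for $M+1$. Consider the function $z\mapsto\vec d(f^{q'}(i),f^{q'}(z))$ on the closed ball of radius $S$ about $i$. By Proposition 6(3), it depends weakly continuously on $q'\in\mathcal B_R$. By (U) and equivariance, there is $\delta>0$ such that
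$$\Big|\alpha_j\vec d\big(f^{tq}(z),f^{tq}(z')\big)-\alpha_j\vec d\big(f^{t'q}(z),f^{t'q}(z')\big)\Big|\le1$$
whenever $|t-t'|\le\delta$ and $d(z,z')\le S$.

Suppose $f^{tq}$ is a positive embedding. By (M3), all the maps $f^{t'q}$ with $|t-t'|\le\delta$ are $(M',\Pi)$-embeddings. Positivity is open and closed among such embeddings, so by Proposition 6(3) it is locally constant in $t'$. Hence they are all positive.

Since $\delta$ is independent of $t$, we reach $t=1$ in finitely many steps. Theorem C and Proposition 6(1) give the stated bound on $\|\xi^q\|$.

**Step 2: every $f_\xi$ is a Hitchin map.** By Lemma 2(3), there is a $\mathbf d$-continuous path $\xi_t$ in some $\mathcal P_R$ from the Fuchsian curve to $\xi$.

For $\zeta\in\mathcal P_R$, define $E(\zeta)\in\exp\mathfrak p$ by $f_\zeta(i)=E(\zeta)o$. Uniqueness in Proposition 4 gives $f_\zeta\gamma=g_\zeta(\gamma)f_{\zeta\cdot\gamma}$. Therefore
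$$F_\zeta(z)=g_\zeta(\gamma_z)\,E(\zeta\cdot\gamma_z)$$
is a continuous frame of $f_\zeta$. In these frames, the Higgs fields satisfy
$$\Phi_\zeta(z)=\Phi_{\zeta\cdot\gamma_z}(i).$$
By Proposition 4, the map $\zeta\mapsto\Phi_\zeta(i)$ is weakly continuous. So the fields $\Phi_{\xi_t}$ are uniformly bounded. By (U), the path $t\mapsto\Phi_{\xi_t}$ is uniformly continuous for the supremum norm on $\mathbb H$.

By (19) and Proposition 6(2), there is a single compact set $\mathcal K$ containing the image of every bounded lift of every $\Phi_{\xi_t}$. Apply the inverse function theorem uniformly over $\mathcal K$. It gives $\delta>0$ such that, for each $a\in\mathcal K$, the map $\Psi$ has a local inverse on the $\delta$-ball about $\Psi(a)$ sending $\Psi(a)$ to $a$. These inverses depend continuously on $a$ and take values in a fixed compact set.

Consequently, if $\Phi_{\xi_t}$ has a bounded lift and $\sup|\Phi_{\xi_{t'}}-\Phi_{\xi_t}|<\delta$, then $\Phi_{\xi_{t'}}$ has a bounded lift. That lift again takes values in $\mathcal K$. We reach $t=1$ in finitely many steps. So $f_\xi=f^q$ for some $q\in\mathcal B$.

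**Step 3: the correspondence.** By Step 1, the map $q\mapsto\xi^q$ is well defined and bounded on bounded sets. It is equivariant by §7.2 and surjective by Step 2. It is injective because $\xi^q$ determines $f^q$ by Proposition 4, and $f^q$ determines $q$ by (19).

By Proposition 4 and (19), the inverse map is bounded and weakly continuous on each $\mathcal P_R$. Since $\mathcal P_R$ is compact, it is a weak homeomorphism onto its image. Every ball of $\mathcal B$ lies in such an image. So $q\mapsto\xi^q$ is weakly continuous on balls as well.

Finally, apply (U) to $q\mapsto\mathrm{cr}_j(\xi^q)$ and to $\xi\mapsto q_j(i)$. This gives uniform continuity on bounded sets in both directions. ∎

**Proof of Corollary B.** Take $\Gamma$-fixed points in Theorem A. The fixed points in $\mathcal B$ are the bounded differentials on $\Gamma\backslash\mathbb H$. The class of $\xi$ is fixed exactly when, for each $\gamma\in\Gamma$, there is $\varrho(\gamma)\in G$ with $\xi\gamma=\varrho(\gamma)\xi$. Since $G$ acts freely on positive triples, $\varrho(\gamma)$ is unique and $\varrho$ is a homomorphism. ∎

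## References

[Ah] L. Ahlfors, *Lectures on Quasiconformal Mappings*, 2nd ed., AMS, 2006.

[BDL] S. Bronstein, C. Davalo, Q. Li, *Anosov representations from cyclic Higgs bundles*, arXiv:2611.14302.

[BH] Y. Benoist, D. Hulin, *Cubic differentials and hyperbolic convex sets*, J. Differential Geom. 98 (2014).

[DL] S. Dai, Q. Li, *Bounded differentials on unit disk and the associated geometry*, arXiv:2209.01384.

[Do] S. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[FTWZ] X. Flamm, N. Tholozan, T. Wang, T. Zhang, *Positive representations over real closed fields*, arXiv:2601.05102.

[GLW] O. Guichard, F. Labourie, A. Wienhard, *Positivity and representations of surface groups*, arXiv:2106.14584.

[Gu] O. Guichard, *Composantes de Hitchin et représentations hyperconvexes de groupes de surface*, J. Differential Geom. 80 (2008).

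[GW] O. Guichard, A. Wienhard, *Generalizing Lusztig's total positivity*, Invent. Math. 239 (2025).

[Hi] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).

[KLP1] M. Kapovich, B. Leeb, J. Porti, *A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings*, Geom. Topol. 22 (2018).

[KLP2] M. Kapovich, B. Leeb, J. Porti, *Morse actions of discrete groups on symmetric spaces*, arXiv:1403.7671.

[Ko1] B. Kostant, *Lie group representations on polynomial rings*, Amer. J. Math. 85 (1963).

[Ko2] B. Kostant, *On Whittaker vectors and representation theory*, Invent. Math. 48 (1978).

[KR] B. Kostant, S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971).

[La] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[Li] Q. Li, *Harmonic maps for Hitchin representations*, arXiv:1806.06884.

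[LiT] P. Li, L.-F. Tam, *Uniqueness and regularity of proper harmonic maps II*, Indiana Univ. Math. J. 42 (1993).

[LM] Q. Li, T. Mochizuki, *Higgs bundles in the Hitchin section over non-compact hyperbolic surfaces*, arXiv:2307.03365.

[LT] F. Labourie, J. Toulisse, *Quasicircles and quasiperiodic surfaces in pseudo-hyperbolic spaces*, arXiv:2010.05704.

[Lu] G. Lusztig, *Total positivity in reductive groups*, in Lie Theory and Geometry, Progr. Math. 123, 1994.

[Ma] V. Marković, *Harmonic maps and the Schoen conjecture*, J. Amer. Math. Soc. 30 (2017).

[RS] J. M. Riestenberg, P. Smillie, *Harmonic maps to Hadamard spaces and a universal higher Teichmüller space*, arXiv:2511.11469.

[Si] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).

[SSS] N. Saldanha, B. Shapiro, M. Shapiro, *Finiteness of rank for Grassmann convexity*, C. R. Math. 361 (2023).

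[Wa] T. Wan, *Constant mean curvature surface, harmonic maps, and universal Teichmüller space*, J. Differential Geom. 35 (1992).
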